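\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\newtheorem{Ex}[Lem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Per}{\mathcal P}
\newcommand{\Ent}{\mathcal S}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator*{\essinf}{ess\,inf}

\title{Sharp continuity and concavity of the isoperimetric profile under a lower Ricci bound alone}
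\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\sc Abstract.} Let $M^n$ be a complete Riemannian manifold with $\Ric\ge(n-1)k$. We prove that its isoperimetric profile satisfies $|I_M(v)-I_M(v')|\le I_k(|v-v'|)$ for all volumes, where $I_k$ is the profile of the space form of curvature $k$. This modulus of continuity is optimal, and no lower bound on the volume of unit balls is assumed. If $M$ collapses, $I_M$ is globally Lipschitz with the optimal constant $(n-1)\sqrt{-k}$. We also prove the sharp inequality $-I''I\ge K+(I')^2/(N-1)$ in every $\CD(K,N)$ space with $1<N\le\infty$, possibly collapsed or branching. This proves a conjecture of Antonelli, Pasqualetto, Pozzetta and Semola, and answers their question on the profile of $\CD(K,N)$ spaces. The main tool is a Heintze--Karcher inequality, which also yields the L\'evy--Gromov inequality without a non-branching assumption.

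\bigskip
\noindent{\bf AMS subject classification:} 49Q20, 53C21, 53C23, 49Q22.

\tableofcontents

\section{Introduction}\label{S:intro}

Riemannian manifolds are smooth, connected, without boundary and of dimension $n\ge2$. Their volume measure is $V$. We write $\mathbb M^n_k$ for the simply connected space form of curvature $k$, and $\omega_n$ for the volume of the unit ball of $\R^n$.

A metric measure space $(X,d,m)$ is a complete separable metric space with more than one point, endowed with a Borel measure that has full support and is finite on bounded sets. All sets are Borel. The distance from a closed set $C$ is $d_C$, the slope of a function is $\lip g(x)=\limsup_{y\to x}|g(y)-g(x)|/d(x,y)$, and $W_2$ is the quadratic Wasserstein distance.

We fix $K\in\R$ and $1<N\le\infty$, with the convention $1/\infty=0$. If $N<\infty$ we put $k=K/(N-1)$, we let $\sn$ solve $\sn''+k\sn=0$, $\sn(0)=0$, $\sn'(0)=1$, and we put $\cs=\sn'$. Finally,
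\[
T_*:=\begin{cases}\pi/\sqrt k&\text{if }K>0,\ N<\infty,\\ \infty&\text{otherwise},\end{cases}
\qquad
h:=\begin{cases}\sqrt{-K(N-1)}&\text{if }K<0,\\ 0&\text{if }K\ge0.\end{cases}
\]
Note that $h=\infty$ exactly when $K<0$ and $N=\infty$.

\subsection{The isoperimetric profile}

\begin{Def}
The \textbf{perimeter} of $E\subset X$ is
\[
\Per(E):=\inf\Big\{\liminf_{j}\int\lip g_j\,dm:\ g_j:X\to[0,1]\text{ Lipschitz},\ \int|g_j-1_E|\,dm\to0\Big\}.
\]
The \textbf{isoperimetric profile} is $I_X(v):=\inf\{\Per(E):m(E)=v\}$, for $v\in[0,m(X)[$.
\end{Def}

For sets of finite measure this is the standard perimeter, see \cite[Section 3]{ADG}. On a complete manifold it is the classical one \cite{MPPP}, and $I_M$ does not change if only smooth relatively compact open sets compete \cite[Theorem 1]{MN}. We write $I_k$ for the profile of $\mathbb M^n_k$, that is, the boundary area of a geodesic ball as a function of its volume.

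We shall use lower Ricci bounds in the form introduced by Lott, Sturm and Villani \cite{LV,St1,St2}, and we follow Sturm's definition. Let $U(\rho)=-\rho^{1-1/N}$ if $N<\infty$ and $U(\rho)=\rho\log\rho$ if $N=\infty$. The entropy of $\mu=\rho m$ is $\Ent(\mu):=\int U(\rho)\,dm$. For $N<\infty$ and $0<\theta<T_*$ put
\[
\tau^{(s)}(\theta):=s^{1/N}\big(\sn(s\theta)/\sn\theta\big)^{1-1/N},
\]
and let $\tau^{(s)}(0):=s$ and $\tau^{(s)}(\theta):=\infty$ for $\theta\ge T_*$. A \textbf{$\CD(K,N)$ space} has the following property. For any two probability measures $\mu_0=\rho_0m$, $\mu_1=\rho_1m$ with bounded support and finite entropy, there are an optimal coupling $\pi$ and a $W_2$-geodesic $(\mu_s)$ of absolutely continuous measures joining them such that, for $0<s<1$,
\begin{align}
-\Ent(\mu_s)&\ge\int\Big[\tau^{(1-s)}(d(x,y))\rho_0(x)^{-\frac1N}+\tau^{(s)}(d(x,y))\rho_1(y)^{-\frac1N}\Big]d\pi&&(N<\infty),\label{E:CDN}\\
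\Ent(\mu_s)&\le(1-s)\Ent(\mu_0)+s\Ent(\mu_1)-\tfrac K2s(1-s)W_2^2(\mu_0,\mu_1)&&(N=\infty).\label{E:CDinf}
\end{align}
We also recall from \cite{St1,St2} that such a space is a length space, that $m(X)<\infty$ if $K>0$, and that a complete $M^n$ with $\Ric\ge(n-1)k$ is a $\CD((n-1)k,n)$ space. The $\RCD(K,N)$ spaces form a subclass of the $\CD(K,N)$ spaces.

\subsection{Main results}

\begin{Thm}[Sharp modulus of continuity]\label{T:modulus}
Let $M^n$ be a complete Riemannian manifold with $\Ric\ge(n-1)k$. Then $I_M$ is locally Lipschitz on $]0,V(M)[$, and
\begin{equation}\label{E:modulus}
|I_M(v)-I_M(v')|\le I_k(|v-v'|)\qquad\text{for all }v,v'\in[0,V(M)[.
\end{equation}
If moreover $\inf_{x\in M}V(B(x,1))=0$, then $k\le0$ and
\begin{equation}\label{E:collapsed}
|I_M(v)-I_M(v')|\le(n-1)\sqrt{-k}\,|v-v'|\qquad\text{for all }v,v'\in[0,V(M)[.
\end{equation}
\end{Thm}

\begin{Cor}\label{C:Holder}
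If $M^n$ is complete and $\Ric\ge(n-1)k$ with $k\le0$, then for all $v,v'\in[0,V(M)[$
\[
|I_M(v)-I_M(v')|\le n\omega_n^{1/n}|v-v'|^{\frac{n-1}n}+(n-1)\sqrt{-k}\,|v-v'|.
\]
\end{Cor}

\begin{Rem}
Equality holds in \eqref{E:modulus} for $M=\mathbb M^n_k$ and $v'=0$. Equality holds in \eqref{E:collapsed}, with $k=-1$, for $\R\times\mathbb T^{n-1}$ with the metric $dt^2+e^{2t}g_{\rm flat}$. Indeed $\operatorname{div}\partial_t=n-1$ gives $I_M(v)\ge(n-1)v$ there. Lipschitz regularity cannot be improved to $C^1$, since the profile of a flat cylinder $S^1\times\R$ has a corner.
\end{Rem}

We say that $\phi$ \textbf{touches $I_X$ from below} at $v$ if $\phi(v)=I_X(v)$ and $\phi\le I_X$ near $v$.

\begin{Thm}[Sharp differential inequality]\label{T:profile}
Let $(X,d,m)$ be a $\CD(K,N)$ space, with $K\in\R$ and $1<N\le\infty$.
\begin{enumerate}[(a)]
\item The inequality
\begin{equation}\label{E:ODE}
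-I_X''\,I_X\ge K+\frac{(I_X')^2}{N-1}
\end{equation}
holds on $]0,m(X)[$ in the viscosity sense. That is, every $C^2$ function touching $I_X$ from below at a point satisfies it at that point.
\item If $N<\infty$, or $K\ge0$, or $m(X)<\infty$, then $I_X$ is finite and locally Lipschitz on $]0,m(X)[$. In the remaining case this is true on every open interval where $I_X$ is bounded away from zero.
\end{enumerate}
\end{Thm}

\begin{Rem}
The exception in (b) is necessary. Example \ref{Ex:jump} is an $\RCD(-1,\infty)$ space of infinite measure whose profile is discontinuous.
\end{Rem}

Both theorems rest on an estimate for the neighbourhoods of sets whose mean curvature is bounded in a variational sense.

\begin{Def}\label{D:H}
Let $m(E)>0$ and $\Per(E)<\infty$, and let $E$ or $X\setminus E$ have finite measure. We say that $E$ has \textbf{mean curvature at most} $\lambda\in\R$ if there are $\eps_0,c_0>0$ such that
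\[
\Per(E)\le\Per(F)+\lambda\,m(E\setminus F)+c_0\,m(F\setminus E)\qquad\text{whenever }m(E\Delta F)\le\eps_0.
\]
\end{Def}

Let $E^*$ be the support of $m|_E$, and let $E^t:=\{d_{E^*}\le t\}$. For $t\ge0$ put
\[
J_\lambda(t):=\Big(\cs t+\frac{\lambda}{N-1}\sn t\Big)^{N-1}\quad(N<\infty),\qquad J_\lambda(t):=e^{\lambda t-Kt^2/2}\quad(N=\infty).
\]
In the first case $J_\lambda$ is set equal to $0$ after the first zero of the bracket.

\begin{Thm}[Heintze--Karcher inequality]\label{T:HK}
Let $E$ have mean curvature at most $\lambda$ in a $\CD(K,N)$ space, $1<N\le\infty$. Then
\begin{equation}\label{E:HK}
(d_{E^*})_\#\big(m|_{X\setminus E}\big)\le\Per(E)\,J_\lambda(t)\,dt\qquad\text{as measures on }[0,\infty[.
\end{equation}
In particular $m(E^t\setminus E)\le\Per(E)\int_0^tJ_\lambda$ and $\Per(E^t)\le\Per(E)J_\lambda(t)$ for every $t>0$.
\end{Thm}

For $K>0$ let $\varrho$ be the probability density on $\R$ proportional to $1_{[0,T_*]}\sn^{N-1}$ if $N<\infty$, and to $e^{-Kx^2/2}$ if $N=\infty$. The model profile is defined by $I_{K,N}(\int_{-\infty}^x\varrho):=\varrho(x)$.

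\begin{Cor}[L\'evy--Gromov and Bakry--Ledoux inequalities]\label{C:LG}
In every $\CD(K,N)$ space with $K>0$, $1<N\le\infty$ and $m(X)=1$, we have $I_X\ge I_{K,N}$.
\end{Cor}

Our starting point is the theorem of Mu\~noz Flores and Nardulli \cite[Theorem 2]{MN}. It states that $I_M$ is locally $(1-\frac1n)$-H\"older continuous when $\Ric\ge(n-1)k$ and all unit balls have volume at least $v_0>0$, and its estimate degenerates as $v_0\to0$. Some hypothesis is needed, because there are complete manifolds with discontinuous profile \cite{NP,PS}. The remarks in \cite[Section 1.2]{MN} ask whether continuity survives collapsing, even granting the existence of isoperimetric regions, and whether the H\"older estimate is uniform down to volume zero. Theorem \ref{T:modulus} and Corollary \ref{C:Holder} answer both questions positively, with no existence assumption.

For compact manifolds, inequalities like \eqref{E:ODE} go back to Bavard--Pansu, Gallot and Bayle \cite{BP,Gal,Bay}. The strongest earlier result known to us is due to Antonelli, Pasqualetto, Pozzetta and Semola \cite[Theorem 1.1]{APPS}; see also the survey \cite{Poz}. They prove \eqref{E:ODE}, and hence local Lipschitz continuity, for $\RCD(K,N)$ spaces with $N<\infty$, $m=\mathcal H^N$ and $\inf_xm(B(x,1))>0$. They use the volume bound to find isoperimetric regions in limit spaces at infinity. They conjecture \eqref{E:ODE} for $\RCD(K,\infty)$ spaces \cite[Conjecture 1.3]{APPS}, and ask whether it holds in $\CD(K,N)$ spaces \cite[Question 1.4]{APPS}. Theorem \ref{T:profile} settles both points, and to our knowledge it is new already for collapsed smooth manifolds with $K<0$. Their question also concerns a Laplacian comparison, which we do not treat here.

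Theorem \ref{T:HK} is modelled on \cite{HK}. Nonsmooth versions were proved in \cite{APPS} for isoperimetric regions in noncollapsed spaces, and by Ketterer \cite{Ket} in essentially non-branching spaces, with a mean curvature defined by needle decomposition. Corollary \ref{C:LG} follows from it by Gromov's argument \cite[Appendix C]{Gr}. For $N<\infty$ the corollary was proved by Cavalletti and Mondino \cite{CM} in essentially non-branching spaces. For $N=\infty$ it was known for diffusion generators \cite{BL} and for $\RCD(K,\infty)$ spaces \cite{AM}. The case $v'=0$ of \eqref{E:modulus} is the comparison $I_M\le I_k$ of \cite{MJ,MoN}.

Our proofs do not use isoperimetric regions. Ekeland's principle provides almost minimizers that satisfy Definition \ref{D:H}, and this requires no compactness. To prove Theorem \ref{T:HK} we replace the boundary of $E$ by a thin layer and move the layer by the Hopf--Lax formula. A one-sided minimization bounds the expansion of the layer during a short time $r$. Convexity of the entropy then extends the bound to later times. We let the thickness of the layer vary linearly in time, and optimizing the rate gives the exponent $N-1$ in place of $N$.

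The use of the Hopf--Lax formula to propagate mean curvature bounds comes from Mondino--Semola \cite{MS} and \cite{APPS}, where it relies on the $\RCD$ calculus. Dealing with branching by selecting measures through a minimization is in the spirit of Rajala \cite{Raj}.

\subsection{Plan of the article}
\begin{enumerate}
\item Section \ref{S:HK} contains the proof of Theorem \ref{T:HK}.
\item Section \ref{S:profile} deduces Theorem \ref{T:profile} and Corollary \ref{C:LG}, and gives the discontinuous example.
\item Section \ref{S:manifold} returns to manifolds and proves Theorem \ref{T:modulus} and Corollary \ref{C:Holder}.
\end{enumerate}

\section{The Heintze--Karcher inequality in $\CD(K,N)$ spaces}\label{S:HK}

In this section and the next, $(X,d,m)$ is a $\CD(K,N)$ space.

\subsection{Preliminary lemmas}

By its definition, the perimeter is invariant under complementation and lower semicontinuous with respect to $m(E\Delta F)$. If $C\neq\emptyset$ is closed and $t>0$, testing with piecewise affine functions of $d_C$ gives
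\begin{equation}\label{E:Mink}
\Per(\{d_C\le t\})\le\liminf_{\eps\downarrow0}\frac{m(\{t\le d_C\le t+\eps\})}\eps.
\end{equation}
The first lemma is a small variant of the main result of \cite{ADG}, and we follow the proof given there.

\begin{Lem}\label{L:recovery}
Let $m(E)>0$ and $\Per(E)<\infty$, and let $E$ or $X\setminus E$ have finite measure. There are positive numbers $r_j\to0$ and closed sets $C_j$ such that
\begin{gather*}
m(C_j\Delta E)\to0,\qquad m(\{d_{C_j}<3r_j\}\setminus E)\to0,\qquad\sup_{C_j}d_{E^*}\to0,\\
m(\{0<d_{C_j}<r_j+2r_j^3\})\le r_j(\Per(E)+o(1)).
\end{gather*}
\end{Lem}

\begin{proof}
Fix $0<\eps<\frac14$ and let $(g_i)$ be an optimal sequence in the definition of $\Per(E)$. Using $1$-Lipschitz cut-off functions on large balls, we may assume that $g_i$ has bounded support if $m(E)<\infty$, and that $1-g_i$ has bounded support otherwise. Put $\zeta=\min\{1,(2-2d_{E^*}/\eps)_+\}$. Then
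\[
\int\lip(\zeta g_i)\,dm\le\int\lip g_i\,dm+\frac2\eps\int_{X\setminus E}g_i\,dm.
\]
So for large $i$ the function $g=\zeta g_i$ satisfies $\int|g-1_E|\,dm<\eps^2$ and $\int\lip g\,dm<\Per(E)+\eps$. It vanishes where $d_{E^*}\ge\eps$.

Let $g^R(x)=\sup_{B(x,R)}g$. For $R\le1$ the functions $(g^R-g)/R$ are uniformly bounded and vanish outside a fixed set of finite measure, namely a neighbourhood of the support of $g$ in the first case, and $\{g<1\}$ in the second. Their upper limit as $R\to0$ is at most $\lip g$. Hence, for small $R$,
\[
\int_0^1m(\{0<d_{\{g\ge a\}}<R\})\,da\le\int(g^R-g)\,dm<R(\Per(E)+\eps).
\]
Take $R=r+2r^3$, with $r<\eps$ so small that also $3r\operatorname{Lip}(g)<\eps/2$. For some $a\in\,]\eps,1-\eps[$ the set $C=\{g\ge a\}$ satisfies $m(\{0<d_C<R\})\le R(\Per(E)+\eps)/(1-2\eps)$. Moreover $m(C\Delta E)\le\eps$. Since $g\ge\eps/2$ on $\{d_C<3r\}$, we have $m(\{d_C<3r\}\setminus E)\le2\eps$. Let $\eps\to0$.
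\end{proof}

We write $|\nu|$ for the total mass of a measure $\nu$.

\begin{Lem}\label{L:entropy}
Consider absolutely continuous measures of mass at most $1$ on a fixed bounded set.
\begin{enumerate}[(i)]
\item If $\nu\ne0$ is concentrated on a set $Z$ of finite measure, then $\Ent(\nu)\ge m(Z)\,U(|\nu|/m(Z))$.
\item As $|\nu''|\to0$ we have $\Ent(\nu+\nu'')\ge\Ent(\nu)-o(1)$, uniformly in $\nu$. If $\nu''\le c\,m$ with $c$ fixed, then also $\Ent(\nu+\nu'')\le\Ent(\nu)+o(1)$, uniformly in $\nu$.
\item Let $(\kappa_z)_{z\in Z}$ be a Markov kernel with $\int_Z\kappa_z\,dm(z)\le\Lambda m$. Let $\nu$ be concentrated on $Z$ and put $\nu'=\int\kappa_z\,d\nu(z)$. Then $\Lambda^{1/N}\Ent(\nu')\le\Ent(\nu)$ if $N<\infty$, and $\Ent(\nu')\le\Ent(\nu)+|\nu|\log\Lambda$ if $N=\infty$.
\end{enumerate}
\end{Lem}

\begin{proof}
Item (i) is Jensen's inequality. The first part of (ii) follows from $U(a+b)\ge U(a)+U(b)$ and from (i) applied to $\nu''$. The second part is clear for $N<\infty$, since $U$ decreases. For $N=\infty$ put $\eps=|\nu''|$. By convexity,
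\[
\Ent(\nu+\nu'')\le(1-\eps)\Ent\Big(\frac{\nu}{1-\eps}\Big)+\eps\,\Ent\Big(\frac{\nu''}\eps\Big)\le\Ent(\nu)-\log(1-\eps)+\eps\log\frac c\eps.
\]
For (iii), write $\int_Z\kappa_z\,dm=\vartheta m$, $\nu=\rho m$ and $\nu'=\rho'm$. With respect to the measure $\kappa_z(dx)\,m(dz)$, the function $\rho'(x)/\vartheta(x)$ is the conditional mean of $\rho(z)$ given $x$. Jensen's inequality gives $\int\vartheta\,U(\rho'/\vartheta)\,dm\le\Ent(\nu)$, and we conclude by $\vartheta\le\Lambda$.
\end{proof}

We shall also use Strassen's theorem \cite[Theorem 11]{Str} in the following form.

\begin{Lem}[Strassen]\label{L:Strassen}
Let $\alpha,\beta$ be finite Borel measures on $X$ and let $\Gamma\subset X\times X$ be closed. Suppose that
\[
\alpha(Z)\le\beta(\{x:(x,z)\in\Gamma\text{ for some }z\in Z\})\qquad\text{for every compact }Z.
\]
Then there is a measure concentrated on $\Gamma$ whose $z$-marginal is $\alpha$ and whose $x$-marginal is at most $\beta$.
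\end{Lem}

The usual statement has $|\alpha|=|\beta|$. One reduces to it by adding an isolated point $z$ of mass $|\beta|-|\alpha|$ that is related to every $x$. Compact sets suffice by inner regularity.

\subsection{Construction of a thin layer}

Until the end of the section, $E$ has mean curvature at most $\lambda_0$. We fix
\[
\lambda>\lambda_0,\qquad0<T<T_*,\qquad\ell>-1/T,\qquad L(t):=1+\ell t.
\]
Let $r=r_j$ and $C=C_j$ be given by Lemma \ref{L:recovery}, with $j$ large, and put
\[
\delta:=r^3,\qquad\Lambda:=(1+\lambda r)L(r).
\]
The constants in $O(\cdot)$ depend only on $K,N,\lambda,T,\ell$. The symbol $o(1)$ refers to $j\to\infty$.

For $t>0$ consider the cost
\[
c_t(x,y):=\frac{d(x,y)^2-t^2}{2t}.
\]
Writing $d=d(x,y)$, we have
\begin{equation}\label{E:cost}
c_t=(d-t)\frac{d+t}{2t}=(d-t)+\frac{(d-t)^2}{2t},\qquad\text{so that}\quad|d-t|\le2|c_t|.
\end{equation}
Let $f:X\to[0,\delta]\cup\{\infty\}$ be lower semicontinuous, and suppose that the closed set $A:=\{f\le\delta\}$ is not empty. We associate with $f$ the functions
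\[
f_t(y):=\inf_{x\in A}\{f(x)+c_t(x,y)\},\qquad u(y):=\inf_{x\in A}\{f(x)+d(x,y)\}.
\]
They are locally Lipschitz, because for $y$ in a bounded set the infima can be restricted to a bounded set. By \eqref{E:cost},
\begin{equation}\label{E:elementary}
d_A\le u\le d_A+\delta,\qquad f_t\ge u-t,\qquad f_t\le0\ \text{ on }\{d_A<t-2\delta\}.
\end{equation}
The \textbf{layer} at time $t$ and the \textbf{defect} of a pair $(x,y)\in A\times X$ are
\[
\Omega_t:=\{0<f_t<L(t)\delta\},\qquad D_t(x,y):=f(x)+c_t(x,y)-f_t(y)\ge0.
\]

Let $r^2\le t\le T$. If $|u(y)-t|=O(\delta)$, then the almost minimizers $x$ in the definition of $u(y)$ satisfy $|d(x,y)-t|=O(\delta)$. Since $\delta^2/t\le r\delta$, \eqref{E:cost} gives $f_t(y)\le u(y)-t+O(r\delta)$. By \eqref{E:elementary} this applies to every $y\in\Omega_t$. Hence, for a constant $c_1=O(1)$,
\begin{equation}\label{E:layer}
\{0<u-t<(L(t)-c_1r)\delta\}\subset\Omega_t\subset\{-c_1r\delta<u-t<L(t)\delta\}\qquad(r^2\le t\le T).
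\end{equation}

\begin{Lem}\label{L:layer}
For all large $j$ one can choose $f$ with the following properties.
\begin{enumerate}[(i)]
\item For all $x\in A$ and $\eps>0$, the set $\{x'\in B(x,\eps):f(x')<f(x)+\eps\}$ has positive measure.
\item $A\subset C$, and $u\to d_{E^*}$ pointwise as $j\to\infty$.
\item There is $\sigma\in[r^2,r]$ with $m(\Omega_\sigma)\le\delta(\Per(E)+o(1))$.
\item For every bounded $\Omega\subset\Omega_r$ there is a Markov kernel $(\kappa_z)_{z\in\Omega}$ such that $\int_\Omega\kappa_z\,dm(z)\le\Lambda m$ and, for a.e.\ $z$, $\kappa_z$ is concentrated on $\{x\in A:D_r(x,z)=0\}$.
\end{enumerate}
\end{Lem}

\begin{proof}
\emph{Step 1: a one-sided minimizer.} Let $\eps_1=\frac12\min\{\eps_0,m(E)\}$, with $\eps_0$ as in Definition \ref{D:H}. Let $\mathcal K$ be the class of lower semicontinuous functions $f:X\to[0,\delta]\cup\{\infty\}$ such that $f=\infty$ outside $C$ and
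\[
\mathcal R(f):=\int_C\min\{1,f/\delta\}\,dm\le\eps_1.
\]
For $f\in\mathcal K$ we have $m(C\setminus A)\le\eps_1$, so $A\ne\emptyset$. With $\chi(a)=\min\{1,(1-a)_+\}$, define
\[
\mathcal F(f):=\int_X\Big[\chi\Big(\frac{f_r}{L(r)\delta}\Big)-1_C\Big]dm+(1+\lambda r)\mathcal R(f).
\]
By \eqref{E:elementary}, the integrand vanishes on $A$ and outside $\{d_C<r+2\delta\}$. So $\mathcal F$ is finite and $\mathcal F\ge-\eps_1$. The function $f^0$ equal to $0$ on $C$ and to $\infty$ elsewhere satisfies $\mathcal F(f^0)\le r(\Per(E)+o(1))$, by Lemma \ref{L:recovery}.

Choose inductively $f^{i+1}\in\mathcal K$ with $f^{i+1}\ge f^i$, $\mathcal F(f^{i+1})\le\mathcal F(f^i)$ and
\[
\mathcal F(f^{i+1})\le\inf\{\mathcal F(g):g\in\mathcal K,\ g\ge f^i\}+2^{-i}.
\]
Let $f=\sup_if^i$. Then $f\in\mathcal K$, $\mathcal R(f^i)\to\mathcal R(f)$ and $f_r\ge(f^i)_r$. Thus $\mathcal F(f)\le\lim_i\mathcal F(f^i)$, and
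\begin{equation}\label{E:minimal}
\mathcal F(f)\le r(\Per(E)+o(1)),\qquad\mathcal F(f)\le\mathcal F(g)\quad\text{for all }g\in\mathcal K\text{ with }g\ge f.
\end{equation}
The function $x\mapsto\lim_{\eps\downarrow0}\essinf_{B(x,\eps)}f$ is lower semicontinuous, is at least $f$ everywhere, and equals $f$ almost everywhere. Replacing $f$ by it preserves \eqref{E:minimal} and gives (i).

\emph{Step 2: $A$ is close to $E$.} Put $\Sigma=\{0<d_A<r-2\delta\}$, $\alpha=m(C\setminus A)$ and $\alpha'=\mathcal R(f)-\alpha\ge0$. By \eqref{E:elementary}, the integral in $\mathcal F(f)$ is at least $m(\Sigma)-\alpha$. Therefore
\begin{equation}\label{E:energy}
m(\Sigma)+\lambda r\alpha+(1+\lambda r)\alpha'\le r(\Per(E)+o(1)).
\end{equation}
In particular $m(\Sigma)\to0$ and $\alpha'\to0$. For $0<t<r-2\delta$, the set $F=\{d_A\le t\}$ then satisfies $m(F\setminus E)=o(1)$ and $m(E\setminus F)=\alpha+o(1)$, uniformly in $t$. As $\alpha\le\eps_0/2$, Definition \ref{D:H} gives $\Per(F)\ge\Per(E)-\lambda_0\alpha-o(1)$. Integrating \eqref{E:Mink} in $t$, we obtain
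\[
m(\Sigma)\ge r(\Per(E)-\lambda_0\alpha-o(1)).
\]
Comparison with \eqref{E:energy} shows that $(\lambda-\lambda_0)\alpha\le o(1)$. Hence
\begin{equation}\label{E:small}
\mathcal R(f)\to0,\qquad m(E\setminus A)\to0,\qquad m(\Sigma)\le r(\Per(E)+o(1)).
\end{equation}
Every ball centred on $E^*$ therefore meets $A$ for large $j$. Also $\sup_Ad_{E^*}\to0$. So $d_A\to d_{E^*}$ pointwise, which proves (ii).

By \eqref{E:layer}, for $\sigma\in[r^2,r-r^2]$ we have $\Omega_\sigma\subset\Sigma$. Moreover, a given point belongs to $\Omega_\sigma$ only for a set of such $\sigma$ of length at most $(1+O(r))\delta$. Thus
\[
\int_{r^2}^{r-r^2}m(\Omega_\sigma)\,d\sigma\le(1+O(r))\,\delta\,m(\Sigma),
\]
and (iii) follows from \eqref{E:small}.

\emph{Step 3: the kernel.} Let $Z\subset\Omega_r$ be compact and nonempty. The function
\[
\psi(x):=\max_{z\in Z}\{f_r(z)-c_r(x,z)\}
\]
is continuous and $\psi\le f$. For small $\eta>0$, let $g$ equal $\max\{f,\psi+\eta\}$ where this is at most $\delta$, and $\infty$ elsewhere. Then $g$ is lower semicontinuous and $g\ge f$. It differs from $f$ only on the bounded set $\{f<\psi+\eta\}$, and
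\[
\mathcal R(g)-\mathcal R(f)\le\frac\eta\delta\,m(\{f<\psi+\eta\}).
\]
By \eqref{E:small}, $g\in\mathcal K$ for small $\eta$. We have $g_r\ge f_r$ everywhere and $g_r\ge f_r+\eta$ on $Z$. For small $\eta$ we also have $0<f_r<L(r)\delta-\eta$ on $Z$. So \eqref{E:minimal} gives
\[
0\le\mathcal F(g)-\mathcal F(f)\le-\frac{\eta}{L(r)\delta}\,m(Z)+(1+\lambda r)\frac\eta\delta\,m(\{f<\psi+\eta\}).
\]
Dividing by $\eta$ and letting $\eta\to0$, we find
\[
m(Z)\le\Lambda\,m(\{f=\psi\})=\Lambda\,m(\{x\in A:D_r(x,z)=0\text{ for some }z\in Z\}).
\]
The set $\Gamma=\{D_r=0\}$ is closed, since $D_r$ is nonnegative and lower semicontinuous. By \eqref{E:cost}, the points related by $\Gamma$ to points of $\Omega$ lie in a bounded set $B$. Apply Lemma \ref{L:Strassen} to $m|_\Omega$ and $\Lambda m|_B$, and disintegrate with respect to $z$. This proves (iv).
\end{proof}

\subsection{Evolution of the layer}

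From now on $f$ and $\sigma$ are those of Lemma \ref{L:layer}. If $N<\infty$, put $\varsigma(t)=\sn(t)/t$, which is smooth and positive on $[0,T_*[$, and $\xi(t)=\cs t+\frac\lambda{N-1}\sn t$. Define
\[
Q(t):=\varsigma(t)^{N-1}\Big(\frac{L(t)}N+\frac{N-1}N\,\frac{\xi(t)}{\varsigma(t)}\Big)_+^N\quad(N<\infty),\qquad Q(t):=e^{(\lambda+\ell)t-Kt^2/2}\quad(N=\infty).
\]

\begin{Lem}\label{L:evolution}
For $2r\le t\le T$ we have $m(\Omega_t)\le(Q(t)+O(r))\,m(\Omega_\sigma)$.
\end{Lem}

\begin{proof}
Fix $j$ and $t$. It is enough to bound $m(Y)$ for a compact set $Y\subset\Omega_t$ of positive measure. Put $\mu_1=m|_Y/m(Y)$. We shall use two interpolation parameters, $s=r/t$ and $s=\sigma/t$. Choose $\eta_0\in\,]0,\delta]$ such that
\begin{equation}\label{E:margin}
\eta_0\le\frac\sigma t\min_Y\min\{f_t,\ L(t)\delta-f_t\}.
\end{equation}
Call a pair $(x,y)\in A\times Y$ \emph{good} if $D_t(x,y)<\eta_0$. By \eqref{E:cost}, good pairs satisfy $d(x,y)=t+O(\delta)$. In particular, the set $A'$ of the points $x$ that occur in a good pair is bounded.

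\emph{Step 1: intermediate points.} Let $(x,y)\in A\times Y$, and let $z$ satisfy
\begin{equation}\label{E:intermediate}
d(x,z)=s\,d(x,y),\qquad d(z,y)=(1-s)\,d(x,y).
\end{equation}
For every $x'\in A$ we have $c_t(x',y)\le c_{st}(x',z)+c_{(1-s)t}(z,y)$, with equality for $x'=x$. Hence
\begin{equation}\label{E:exchange}
D_t(x',y)\le D_t(x,y)+D_{st}(x',z)-D_{st}(x,z).
\end{equation}
Taking the infimum over $x'$ gives $D_{st}(x,z)\le D_t(x,y)$. Since $c_{st}(x,z)=s\,c_t(x,y)$, we also have
\[
f_{st}(z)=(1-s)f(x)+sf_t(y)+\big[sD_t(x,y)-D_{st}(x,z)\big].
\]
The bracket has absolute value at most $D_t(x,y)$. Now $0\le f(x)\le\delta$ and $(1-s)+sL(t)=L(st)$. So \eqref{E:margin} shows that
\begin{equation}\label{E:inlayer}
z\in\Omega_{st}\quad\text{whenever $(x,y)$ is good.}
\end{equation}

\emph{Step 2: choice of the initial measure.} Let $0<\eta\le\eta_0$. By Lemma \ref{L:layer}(i) and the continuity of $f_t$, for each $y\in Y$ there are a set $G\subset A'$ of positive measure and a neighbourhood $Y'$ of $y$ such that $D_t<\eta$ on $G\times Y'$. Cover $Y$ by finitely many of these neighbourhoods, and normalize $m$ on the corresponding sets $G$. We obtain a Markov kernel $(\gamma^\eta_y)_{y\in Y}$ such that $\gamma_y^\eta\le c(\eta)m$ and $\gamma^\eta_y$ is concentrated on $\{D_t(\cdot,y)<\eta\}$.

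Let $\mathcal M_\eta$ be the set of absolutely continuous probability measures $\mu$ on $A'$, of finite entropy, that admit a coupling with $\mu_1$ for which the mean of $D_t$ is at most $\eta$. It contains $\int\gamma^\eta_y\,d\mu_1(y)$. The difference $D_t-d^2/2t$ is a function of $x$ plus a function of $y$. So, for $\mu\in\mathcal M_\eta$, \emph{every} optimal coupling of $\mu$ and $\mu_1$ has mean defect at most $\eta$. Such a coupling gives mass at most $\eta/\eta_0$ to the pairs that are not good.

The number $e(\eta)=\inf_{\mathcal M_\eta}\Ent$ is finite and monotone in $\eta$. Choose $\mu_0\in\mathcal M_\eta$ with $\Ent(\mu_0)\le e(\eta)+\eta$, and let $(\mu_s)$ and $\pi$ be given by the $\CD(K,N)$ condition. Below, $o_\eta(1)$ denotes quantities that tend to $0$ as $\eta\to0$, with $j,t,Y,\eta_0$ fixed.

Gluing optimal couplings, we obtain a random triple $(x,z,y)$ with laws $\mu_0,\mu_s,\mu_1$. Since $(\mu_s)$ is a geodesic, $(x,y)$ is an optimal coupling and \eqref{E:intermediate} holds almost surely. In particular $\mu_s$ is concentrated on a bounded set $B$ independent of $\eta$. Let $\nu_s\le\mu_s$ be the law of $z$ restricted to the event that $(x,y)$ is good. It has mass at least $1-\eta/\eta_0$, and it is concentrated on $\Omega_{st}$ by \eqref{E:inlayer}. For $s=\sigma/t$, Lemma \ref{L:entropy}(i) and (ii) give
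\begin{equation}\label{E:timesigma}
\Ent(\mu_{\sigma/t})\ge m(\Omega_\sigma)\,U\big(1/m(\Omega_\sigma)\big)-o_\eta(1).
\end{equation}

\emph{Step 3: a competitor for $\mu_0$.} Take $s=r/t$, and let $\kappa$ be the kernel of Lemma \ref{L:layer}(iv) for $\Omega_r\cap B$. Given $(x,z,y)$, draw a point $x'$ with law $\kappa_z$ if $(x,y)$ is good, and with law $\gamma^{\eta_0}_y$ otherwise. In the first case \eqref{E:exchange} gives $D_t(x',y)\le D_t(x,y)<\eta_0$. In the second case $D_t(x',y)<\eta_0\le D_t(x,y)$. So almost surely $x'\in A'$ and the defect has not increased.

The law of $x'$ is
\[
\mu_0'=\int\kappa_z\,d\nu_s(z)+\nu'',\qquad\text{where }\nu''\le c(\eta_0)m\text{ and }|\nu''|\le\eta/\eta_0.
\]
Lemma \ref{L:entropy}(ii) and (iii) give
\begin{equation}\label{E:timer}
\begin{aligned}
\Lambda^{1/N}\Ent(\mu_0')&\le\Ent(\mu_{r/t})+o_\eta(1)&&(N<\infty),\\
\Ent(\mu_0')&\le\Ent(\mu_{r/t})+\log\Lambda+o_\eta(1)&&(N=\infty).
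\end{aligned}
\end{equation}
In particular $\mu_0'$ has finite entropy, so $\mu'_0\in\mathcal M_\eta$ and $\Ent(\mu_0)\le\Ent(\mu_0')+\eta$. Therefore \eqref{E:timer} also holds with $\mu_0$ in place of $\mu_0'$.

\emph{Step 4: conclusion for $N=\infty$.} We have $\Ent(\mu_1)=-\log m(Y)$ and $W_2^2(\mu_0,\mu_1)=t^2+O(\delta)+o_\eta(1)$. Combine \eqref{E:timer} with \eqref{E:CDinf} for $s=r/t$, and divide by $s$. Since $\frac tr\log\Lambda=(\lambda+\ell)t+O(r)$, we get
\[
\Ent(\mu_0)\le-\log m(Y)+\log Q(t)+O(r)+o_\eta(1).
\]
Insert this in \eqref{E:CDinf} for $s=\sigma/t$, and use \eqref{E:timesigma}. As $s\log Q(t)=O(r)$ and $st^2=O(r)$, letting $\eta\to0$ yields
\[
-\log m(\Omega_\sigma)\le-\log m(Y)+\log Q(t)+O(r).
\]
This is the required bound.

\emph{Step 5: conclusion for $N<\infty$.} Put $a=-\lim_{\eta\to0}e(\eta)\in[0,\infty[$ and $b=m(Y)^{1/N}$. Let $\tau_-^{(s)}$ be the infimum of $\tau^{(s)}(d(x,y))$ over the good pairs. In \eqref{E:CDN} we discard the other pairs. By H\"older's inequality, their contribution to $\int\rho_0^{-1/N}d\pi=-\Ent(\mu_0)$ is at most $(\eta/\eta_0)^{1-1/N}m(A')^{1/N}$. Hence
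\[
-\Ent(\mu_s)\ge\tau_-^{(1-s)}a+\tau_-^{(s)}b-o_\eta(1).
\]
Letting $\eta\to0$ in \eqref{E:timer} and \eqref{E:timesigma}, we obtain
\begin{align}
\Lambda^{1/N}a&\ge\tau_-^{(1-s)}a+\tau_-^{(s)}b\qquad\text{for }s=r/t,\label{E:first}\\
m(\Omega_\sigma)^{1/N}&\ge\tau_-^{(1-s)}a+\tau_-^{(s)}b\qquad\text{for }s=\sigma/t.\label{E:second}
\end{align}
Write $\tau^{(s)}(\theta)=s\,(\varsigma(s\theta)/\varsigma(\theta))^{1-1/N}$, where $\theta=t+O(\delta)$. For $0<s\le r/t$, Taylor's formula gives
\[
\tau_-^{(s)}=s\big(\varsigma(t)^{\frac1N-1}+O(r)\big),\qquad
\tau_-^{(1-s)}=1-s\Big(\frac1N+\frac{N-1}N\,\frac{\cs t}{\varsigma(t)}+O(r)\Big).
\]
Moreover $\Lambda^{1/N}=1+\frac rt\big(\frac{(\lambda+\ell)t}N+O(r)\big)$. So \eqref{E:first} becomes
\[
\big(\varsigma(t)^{\frac1N-1}+O(r)\big)\,b\le\Big(\frac{L(t)}N+\frac{N-1}N\,\frac{\xi(t)}{\varsigma(t)}+O(r)\Big)a.
\]
Thus $b\le qa$ for a positive number $q=Q(t)^{1/N}+O(r)$, and $q=1+O(t)$. For $s=\sigma/t$ the same expansions give $\tau_-^{(1-s)}+q\tau_-^{(s)}=1+O(st)=1+O(r)$. Multiplying \eqref{E:second} by $q$, we conclude that $q\,m(\Omega_\sigma)^{1/N}\ge(1+O(r))\,b$. This is the required bound.
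\end{proof}

It remains to integrate in $t$ and to choose $\ell$.

\begin{proof}[Proof of Theorem \ref{T:HK}]
Since $J_\lambda$ is continuous in $\lambda$, it suffices to prove \eqref{E:HK} in the setting above, where $E$ has mean curvature at most $\lambda_0<\lambda$. Lemmas \ref{L:layer}(iii) and \ref{L:evolution} give
\begin{equation}\label{E:layerbound}
m(\Omega_t)\le\delta\big(\Per(E)Q(t)+o(1)\big)\qquad\text{uniformly for }t\in[2r,T].
\end{equation}
Let $t_1<t_2$ with $0<t_2\le T$, where $t_1$ may be negative, and put $t_1'=\max\{t_1,2r\}$ and $c_2=\max_{[0,T]}L$. If $t_1'+c_2\delta<u(y)<t_2$, the first inclusion in \eqref{E:layer} gives
\[
\int_{t_1'}^{t_2}\frac{1_{\Omega_t}(y)}{L(t)\delta}\,dt\ge1-O(r).
\]
The set $\{u\le2r+c_2\delta\}\setminus E$ is contained in $\{d_C<3r\}\setminus E$, whose measure tends to $0$. By Fubini's theorem and \eqref{E:layerbound},
\[
m(\{t_1+c_2\delta<u<t_2\}\setminus E)\le\Per(E)\int_{\max\{t_1,0\}}^{t_2}\frac{Q(t)}{L(t)}\,dt+o(1).
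\]
By Lemma \ref{L:layer}(ii) and Fatou's lemma, the same bound without $o(1)$ holds for $m(\{t_1<d_{E^*}<t_2\}\setminus E)$. So on $[0,T[$ the left side of \eqref{E:HK} is absolutely continuous, with density at most $\Per(E)Q/L$.

If $N=\infty$, take $\ell=0$, so that $Q/L=J_\lambda$. If $N<\infty$, let $(T,\ell)$ run over the admissible rational pairs. For a given $t\in\,]0,T_*[$, the values $L(t)$ with $T>t$ are dense in $]0,\infty[$. When $\xi(t)>0$, let $L(t)\to\xi(t)/\varsigma(t)$; then $Q(t)/L(t)\to\xi(t)^{N-1}$. When $\xi(t)\le0$, let $L(t)\to0$; then $Q(t)/L(t)\to0$. This proves \eqref{E:HK} on $[0,T_*[$.

If $T_*<\infty$, the first zero $t_0$ of $\xi$ is less than $T_*$. The open set $\{t_0<d_{E^*}<T_*\}$ is then null, hence empty. Since $X$ is connected, $d_{E^*}\le t_0$ everywhere, and \eqref{E:HK} holds on $[0,\infty[$. The last assertion of the theorem follows from \eqref{E:HK} and \eqref{E:Mink}.
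\end{proof}

\section{Lipschitz continuity and the differential inequality for $I_X$}\label{S:profile}

We write $I=I_X$. The function $J_\lambda$ is nondecreasing in $\lambda$. Where it is positive, $w=J_\lambda'/J_\lambda$ solves $w'=-K-w^2/(N-1)$ with $w(0)=\lambda$. Consequently
\begin{equation}\label{E:J}
J_\lambda''(0)=\lambda^2-K-\frac{\lambda^2}{N-1},\qquad\text{and}\qquad J_\lambda(t)\le e^{\lambda t}\ \text{ if }\lambda\le-h.
\end{equation}
The next lemma supplies the sets to which Theorem \ref{T:HK} will be applied.

\begin{Lem}\label{L:Ekeland}
Let $\Phi$ be continuous on a closed interval $S\subset[0,\infty[$. Suppose that $\mathcal G(F):=\Per(F)-\Phi(m(F))$ is nonnegative whenever $m(F)\in S$. Let $\eps>0$, and let $F_0$ satisfy $m(F_0)\in S$ and $\Per(F_0)<\infty$. Then there is a set $E$ with $m(E)\in S$ and
\[
\mathcal G(E)+\eps\,m(E\Delta F_0)\le\mathcal G(F_0),
\]
which has the following property. If $m(E)<m(X)$, $m(E)$ is interior to $S$ and $\lambda=\Phi'(m(E))$ exists, then $E$ has mean curvature at most $\lambda+2\eps$, and $X\setminus E$ has mean curvature at most $-\lambda+2\eps$.
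\end{Lem}

\begin{proof}
The sets with measure in $S$, modulo null sets, form a complete metric space for the distance $m(E\Delta F)$. On it $\mathcal G$ is lower semicontinuous and bounded below. Ekeland's principle \cite{Ek} gives a set $E$ that satisfies the displayed inequality and $\mathcal G(E)\le\mathcal G(F)+\eps\,m(E\Delta F)$ for all $F$ in this space. Under the additional assumptions, for $m(E\Delta F)$ small this implies
\[
\Per(E)\le\Per(F)+(\lambda+2\eps)\,m(E\setminus F)+(-\lambda+2\eps)\,m(F\setminus E).\qedhere
\]
\end{proof}

\begin{Lem}\label{L:positive}
If $m(X)<\infty$, then $I$ is locally bounded away from zero on $]0,m(X)[$.
\end{Lem}

\begin{proof}
Suppose that $m(F_j)\to v\in\,]0,m(X)[$ and $\Per(F_j)\to0$. Lemma \ref{L:Ekeland}, with $\Phi=0$ and $\eps=\frac12$, gives sets $E_j$ of mean curvature at most $1$ with $m(E_j)\to v$ and $\Per(E_j)\to0$. Choose a ball $B$, of radius $R$, with $m(B)>\max\{v,m(X)-v\}$. For large $j$ we have $m(E_j\cap B)>0$, so $B\subset E_j^{2R}$. But $m(E_j^{2R})\to v$ by Theorem \ref{T:HK}, a contradiction.
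\end{proof}

\begin{Lem}\label{L:touch}
Let a $C^1$ function $\phi$ touch $I$ from below at $v\in\,]0,m(X)[$. Put $p=I(v)$ and $\lambda=\phi'(v)$. There are sets $E_j$ with $m(E_j)\to v$ and $\Per(E_j)\to p$ such that $E_j$ and $X\setminus E_j$ have mean curvature at most $\lambda+2/j$ and $-\lambda+2/j$ respectively. For every $\eps>0$, each of the inequalities
\begin{equation}\label{E:twosides}
v\le p\int_0^\infty J_{-\lambda+\eps},\qquad m(X)-v\le p\int_0^\infty J_{\lambda+\eps}
\end{equation}
holds if its integral is finite. Moreover
\begin{equation}\label{E:slope}
-\max\Big\{h,\frac p{m(X)-v}\Big\}\le\lambda\le\max\Big\{h,\frac pv\Big\}.
\end{equation}
\end{Lem}

\begin{proof}
Apply Lemma \ref{L:Ekeland} with $\Phi=\phi$ on a small interval around $v$ and $\eps=1/j$, starting from a set $F_0$ of measure $v$ and perimeter at most $p+j^{-2}$. The resulting sets satisfy $|m(E_j)-v|\le1/j$ and $0\le\mathcal G(E_j)\le j^{-2}$. For large $j$ they have the stated properties. Theorem \ref{T:HK}, applied to $X\setminus E_j$ and to $E_j$, gives \eqref{E:twosides}. If $\lambda>h$, then \eqref{E:twosides} and \eqref{E:J} give $v\le p/\lambda$. If $\lambda<-h$, they give $m(X)-v\le p/|\lambda|$.
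\end{proof}

A continuous function that is differentiable at a point is touched from below there by a $C^1$ function. So, once $I$ is known to be locally Lipschitz, \eqref{E:twosides} and \eqref{E:slope} hold for almost every $v$, with $\lambda=I'(v)$.

\begin{proof}[Proof of Theorem \ref{T:profile}]
(a) Let $\phi\in C^2$ touch $I$ from below at $v$, and keep the notation of Lemma \ref{L:touch}. If $p=0$, then $m(X)=\infty$ by Lemma \ref{L:positive}, so $K\le0$. Also $|\lambda|\le h$ by \eqref{E:slope}. Thus $K+\lambda^2/(N-1)\le0$, which is \eqref{E:ODE}.

Suppose that $p>0$, and put $v_j(t)=m(E_j^t)$. By Theorem \ref{T:HK}, $v_j$ is locally Lipschitz, $v_j(0)=m(E_j)$ and $v_j'\le\Per(E_j)J_{\lambda+2/j}$. So there is $t_0>0$ such that, for all large $j$, $v_j([0,t_0])$ lies in a fixed compact interval on which $0<\phi\le I$. By \eqref{E:Mink},
\[
v_j'(t)\ge\Per(E_j^t)\ge\phi(v_j(t))\qquad\text{for a.e. }t\in[0,t_0].
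\]
Hence $\int_{v_j(0)}^{v_j(t)}1/\phi\ge t$. Let $w$ solve $w'=\phi(w)$, $w(0)=v$. Letting $j\to\infty$, we get
\[
w(t)\le v+p\int_0^tJ_\lambda\qquad\text{for small }t\ge0.
\]
At $t=0$ both sides have value $v$, first derivative $p$ and second derivative $\lambda p$. Comparing third derivatives gives $\phi''(v)p^2+\lambda^2p\le pJ_\lambda''(0)$. By \eqref{E:J}, this is \eqref{E:ODE}.

(b) First note that $m$ has no atoms. Otherwise, let $\mu_0$ be the Dirac mass at an atom $x$, and let $\mu_1$ be the normalized measure of a ball at positive distance from $x$. Then $\mu_s$ is concentrated on a punctured ball around $x$ whose measure tends to $0$ with $s$. By Lemma \ref{L:entropy}(i), this contradicts the bound $\limsup_{s\to0}\Ent(\mu_s)\le\Ent(\mu_0)$ given by \eqref{E:CDN} or \eqref{E:CDinf}.

Fix $\bar v$ and $\gamma>0$ with $S_0:=[\bar v-8\gamma,\bar v+8\gamma]\subset\,]0,m(X)[$. If $h=\infty$, assume that $\inf_{S_0}I>0$. By Lemma \ref{L:positive}, this covers all the cases in the statement. As $m$ has no atoms, some compact set $C$ satisfies $|m(C)-\bar v|<\gamma$. By \eqref{E:Mink}, for a suitable small $t$ the set $F_*=\{d_C\le t\}$ has finite perimeter and $|m(F_*)-\bar v|<\gamma$. For $H>\Per(F_*)/\gamma$ and $|v-\bar v|<\gamma$, define
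\[
I^H(v):=\inf\{\Per(F)+H|m(F)-v|:\ m(F)<\infty\}.
\]
The function $I^H$ is $H$-Lipschitz, $I^H\le I$, and $I^H<3H\gamma$. We show that $I=I^H$ on $]\bar v-\gamma,\bar v+\gamma[$ when $H$ is large.

Let $F_0$ satisfy $\Per(F_0)+H|m(F_0)-v|<3H\gamma$. Lemma \ref{L:Ekeland}, with $\Phi=-H|\cdot-v|$ on $[0,\infty[$ and $\eps=\frac12$, gives a set $E$ with
\[
\Per(E)+H|m(E)-v|\le\Per(F_0)+H|m(F_0)-v|<3H\gamma.
\]
It is enough to prove that $m(E)=v$. Suppose not. Then one of the sets $E$, $X\setminus E$, call it $G$, has mean curvature at most $1-H$. Since $|m(E)-\bar v|<4\gamma$, we have $m(X\setminus G)>4\gamma$.

If $h<\infty$, take $H>\max\{4,h+1\}$. Theorem \ref{T:HK} and \eqref{E:J} give $m(X\setminus G)\le3H\gamma/(H-1)<4\gamma$, a contradiction.

If $h=\infty$, then $J_{1-H}(t)\le e^{-(H-1+K)t}$ on $[0,1]$. For $H$ large, independently of $v$ and $F_0$, Theorem \ref{T:HK} gives
\[
m(G^1\setminus G)\le\frac{3H\gamma}{H-1+K}<4\gamma,\qquad\Per(G^1)\le3H\gamma\,e^{-(H-1+K)}<\inf_{S_0}I.
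\]
This is again a contradiction, because $G^1$ or its complement has measure in $S_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:LG}]
By Theorem \ref{T:profile}(b), it suffices to consider a point $v$ where $\lambda=I'(v)$ exists. Choose $x$ with $\varrho'(x)/\varrho(x)=\lambda$, and put $w=\int_{-\infty}^x\varrho$. Then $J_{\pm\lambda}(t)=\varrho(x\pm t)/\varrho(x)$. Letting $\eps\to0$ in \eqref{E:twosides}, we get
\[
I(v)\ge\max\Big\{\frac vw,\frac{1-v}{1-w}\Big\}\,I_{K,N}(w).
\]
The function $I_{K,N}$ vanishes at $0$ and $1$, and it is concave because $\varrho$ is log-concave. So the right side is at least $I_{K,N}(v)$.
\end{proof}

\begin{Ex}\label{Ex:jump}
We build a continuous density $\rho$ on $X=[0,\infty[$ out of consecutive blocks, indexed by $i\ge1$. On the $i$-th block, $\rho$ first rises from $\eps_i<1$ to a height $H_i>1$ along a translate of $\eps_ie^{x^2/2}$, $x\ge0$. It then falls to $\eps_{i+1}$ along a translate of $\eps_{i+1}e^{x^2/2}$, $x\le0$. The function $x^2/2-\log\rho$ is convex, so $(X,|\cdot|,\rho\,dx)$ is an $\RCD(-1,\infty)$ space.

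Since $e^{-R^2/2}\int_0^Re^{x^2/2}dx\to0$ as $R\to\infty$, we can choose $\eps_i\to0$ so fast that $\{\rho<1\}$ has total measure less than $1$. We then choose $H_i$ so that the interval $S_i$ where $\rho\ge1$ in the $i$-th block has measure $1+1/i$. The measures of the blocks tend to $1$ and their perimeters tend to $0$. Thus $\liminf_{v\to1}I(v)=0$.

On the other hand, the perimeter of a set is the sum of the values of $\rho$ at its essential boundary points. So, up to null sets, a set of perimeter less than $1$ either contains some $S_i$ or misses all of them. Its measure cannot be $1$. Hence $I(1)\ge1$.
\end{Ex}

\section{The sharp modulus of continuity of $I_M$}\label{S:manifold}

We now take $N=n$ and $K=(n-1)k$. Let $V_k(R)=n\omega_n\int_0^R\sn^{n-1}$ be the volume of a ball of radius $R$ in $\mathbb M^n_k$. Then
\begin{equation}\label{E:model}
I_k(V_k(R))=n\omega_n\sn^{n-1}(R),\qquad I_k'(V_k(R))=(n-1)\frac{\cs R}{\sn R}.
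\end{equation}
So $I_k$ is strictly concave and $I_k(w)/w$ is strictly decreasing. If $k\le0$, both $I_k'(w)$ and $I_k(w)/w$ decrease to $h=(n-1)\sqrt{-k}$ as $w\to\infty$.

\begin{proof}[Proof of Theorem \ref{T:modulus}]
Local Lipschitz continuity is a case of Theorem \ref{T:profile}(b).

Given $v\in\,]0,V(M)[$ and $x\in M$, choose $R$ with $V(B(x,R))=v$. The Bishop--Gromov theorem says that $V(B(x,\cdot))/V_k$ is nonincreasing and at most $1$. Together with \eqref{E:Mink}, it gives
\begin{equation}\label{E:ball}
I_M(v)\le v\,\frac{I_k(V_k(R))}{V_k(R)}\le I_k(v).
\end{equation}
In particular $I_M$ is continuous at $0$. If $V(M)<\infty$ we put $I_M(V(M))=0$, so that $I_M(v)=I_M(V(M)-v)$ on $[0,V(M)]$.

Suppose that $\lambda=I_M'(v)$ exists and that $\lambda>h$. By \eqref{E:model} we can write $\lambda=I_k'(w)$ with $w=V_k(R')$. Then $J_{-\lambda}(t)=(\sn(R'-t)/\sn R')^{n-1}$ on $[0,R']$, and $\int_0^\infty J_{-\lambda}=w/I_k(w)$. Letting $\eps\to0$ in \eqref{E:twosides} and using \eqref{E:ball}, we get
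\[
v\le I_M(v)\frac w{I_k(w)}\le I_k(v)\frac w{I_k(w)}.
\]
Hence $v\le w$, and so $\lambda\le I_k'(v)$. We have proved that
\[
I_M'\le\max\{h,I_k'\}=\hat I_k'\qquad\text{almost everywhere}.
\]
Here $\hat I_k=I_k$ if $k\le0$, while for $k>0$ we put $\bar V=V(\mathbb M^n_k)$ and $\hat I_k(v)=I_k(\min\{v,\bar V/2\})$. The function $\hat I_k$ is concave and vanishes at $0$. Thus, for $v<v'$,
\[
I_M(v')-I_M(v)\le\hat I_k(v')-\hat I_k(v)\le\hat I_k(v'-v).
\]
We also have $I_M(v)-I_M(v')\le\hat I_k(v'-v)$. If $V(M)<\infty$, this follows from the symmetry of $I_M$. If $V(M)=\infty$, it follows from $I_M'\ge-h$, which is part of \eqref{E:slope}, and from $\hat I_k'\ge h$.

This proves \eqref{E:modulus}, except when $k>0$ and $v'-v>\bar V/2$. In that case put $v''=V(M)-v'$. Since $V(M)\le\bar V$, we have $|v-v''|\le v+v''\le\bar V-(v'-v)<\bar V/2$. Therefore
\[
|I_M(v)-I_M(v')|=|I_M(v)-I_M(v'')|\le I_k\big(\bar V-(v'-v)\big)=I_k(v'-v).
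\]

Finally, suppose that $V(B(x_i,1))\to0$. Then $M$ is noncompact, so $k\le0$. Fix $v\in\,]0,V(M)[$ and let $V(B(x_i,R_i))=v$. For large $i$ we have $R_i>1$, and $v/V_k(R_i)\le V(B(x_i,1))/V_k(1)$ shows that $R_i\to\infty$. The first inequality in \eqref{E:ball} then gives $I_M(v)\le hv$. If $V(M)<\infty$, symmetry also gives $I_M(v)\le h(V(M)-v)$. By \eqref{E:slope}, $|I_M'|\le h$ almost everywhere, and \eqref{E:collapsed} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:Holder}]
For $k\le0$ we have $1\le\cs\le1+\sqrt{-k}\,\sn$ on $[0,\infty[$. The first inequality gives $V_k(R)\le\omega_n\sn^n(R)$. With the second one and \eqref{E:model}, we obtain
\[
I_k'(w)\le(n-1)(\omega_n/w)^{1/n}+(n-1)\sqrt{-k}.
\]
Integrate from $0$ to $|v-v'|$ and apply \eqref{E:modulus}.
\end{proof}

\begin{thebibliography}{MPPP}
\addcontentsline{toc}{section}{References}
\small

\bibitem[ADG]{ADG} L. Ambrosio, S. Di Marino, N. Gigli, \emph{Perimeter as relaxed Minkowski content in metric measure spaces}, Nonlinear Anal. 153 (2017); arXiv:1603.08412.

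\bibitem[AM]{AM} L. Ambrosio, A. Mondino, \emph{Gaussian-type isoperimetric inequalities in $\RCD(K,\infty)$ probability spaces for positive $K$}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 27 (2016).

\bibitem[APPS]{APPS} G. Antonelli, E. Pasqualetto, M. Pozzetta, D. Semola, \emph{Sharp isoperimetric comparison on non-collapsed spaces with lower Ricci bounds}, arXiv:2201.04916.

\bibitem[BL]{BL} D. Bakry, M. Ledoux, \emph{L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator}, Invent. Math. 123 (1996).

\bibitem[BP]{BP} C. Bavard, P. Pansu, \emph{Sur le volume minimal de $\R^2$}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Bay]{Bay} V. Bayle, \emph{A differential inequality for the isoperimetric profile}, Int. Math. Res. Not. (2004).

\bibitem[CM]{CM} F. Cavalletti, A. Mondino, \emph{Sharp and rigid isoperimetric inequalities in metric-measure spaces with lower Ricci curvature bounds}, Invent. Math. 208 (2017).

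\bibitem[Ek]{Ek} I. Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).

\bibitem[Gal]{Gal} S. Gallot, \emph{In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes}, Ast\'erisque 163--164 (1988).

\bibitem[Gr]{Gr} M. Gromov, \emph{Metric structures for Riemannian and non-Riemannian spaces}, Birkh\"auser, 1999.

\bibitem[HK]{HK} E. Heintze, H. Karcher, \emph{A general comparison theorem with applications to volume estimates for submanifolds}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[Ket]{Ket} C. Ketterer, \emph{The Heintze--Karcher inequality for metric measure spaces}, arXiv:1908.06146.

\bibitem[LV]{LV} J. Lott, C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).

\bibitem[MPPP]{MPPP} M. Miranda Jr., D. Pallara, F. Paronetto, M. Preunkert, \emph{Heat semigroup and functions of bounded variation on Riemannian manifolds}, J. Reine Angew. Math. 613 (2007).

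\bibitem[MoN]{MoN} A. Mondino, S. Nardulli, \emph{Existence of isoperimetric regions in non-compact Riemannian manifolds under Ricci or scalar curvature conditions}, arXiv:1210.0567.

\bibitem[MS]{MS} A. Mondino, D. Semola, \emph{Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds}, arXiv:2107.12344.

\bibitem[MJ]{MJ} F. Morgan, D. L. Johnson, \emph{Some sharp isoperimetric theorems for Riemannian manifolds}, Indiana Univ. Math. J. 49 (2000).

\bibitem[MN]{MN} A. Mu\~noz Flores, S. Nardulli, \emph{Local H\"older continuity of the isoperimetric profile in complete noncompact Riemannian manifolds with bounded geometry}, arXiv:1606.05020.

\bibitem[NP]{NP} S. Nardulli, P. Pansu, \emph{A discontinuous isoperimetric profile for a complete Riemannian manifold}, arXiv:1506.04892.

\bibitem[PS]{PS} P. Papasoglu, E. Swenson, \emph{A surface with discontinuous isoperimetric profile}, arXiv:1803.07375.

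\bibitem[Poz]{Poz} M. Pozzetta, \emph{Isoperimetry on manifolds with Ricci bounded below: overview of recent results and methods}, arXiv:2303.11925.

\bibitem[Raj]{Raj} T. Rajala, \emph{Interpolated measures with bounded density in metric spaces satisfying the curvature-dimension conditions of Sturm}, J. Funct. Anal. 263 (2012).

\bibitem[Str]{Str} V. Strassen, \emph{The existence of probability measures with given marginals}, Ann. Math. Statist. 36 (1965).

\bibitem[St1]{St1} K.-T. Sturm, \emph{On the geometry of metric measure spaces I}, Acta Math. 196 (2006).

\bibitem[St2]{St2} K.-T. Sturm, \emph{On the geometry of metric measure spaces II}, Acta Math. 196 (2006).

\end{thebibliography}
\end{document}
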